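# Bounding genus via $\mathbb Z_2$-genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Hanani–Tutte theorem holds on every surface up to a constant factor in the genus. There is an absolute constant $C$ such that, if a graph can be drawn on a surface of Euler genus $b$ with every two disjoint edges crossing an even number of times, then it embeds in a surface of Euler genus at most $Cb$. The second surface is orientable if the first one is. The same conclusion holds for homological almost-embeddings. The linear order is optimal, and the statement is false for $C=1$.

The proof replaces a drawing by a bilinear form on chains, which can be pulled back along chain maps. We simplify this form by local reductions and show that, once no reduction applies, the size of the graph is linear in the rank of the form.

## 1 Introduction

The theorem of Hanani [Han] and Tutte [Tut] says that a graph is planar as soon as it can be drawn in the plane so that every two disjoint edges cross an even number of times. Such a drawing is called *independently even*. The theorem turns planarity into a system of linear equations over $\mathbb Z_2$. It is the one-dimensional case of the completeness of the van Kampen obstruction.

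On other surfaces, independently even drawings lead to algebraic relaxations of the genus $g(G)$ and the Euler genus $\mathrm{eg}(G)$. The *$\mathbb Z_2$-genus* $g_0(G)$ is the least genus of an orientable surface carrying an independently even drawing of $G$. The *Euler $\mathbb Z_2$-genus* $\mathrm{eg}_0(G)$ is the least Euler genus of any surface carrying one.

Schaefer and Štefankovič [SŠ] raised the problem of how far the genus can be from its relaxation. The Hanani–Tutte theorem extends to the projective plane [PSS, CKPPT] and to the torus [FPS], but it fails in genus four [FK1]. Fulek and Kynčl [FK2] showed that $g$ is bounded by some function of $g_0$, and left the growth of this function undetermined.

### 1.1 Problem statement and results

We determine that growth. Our result also covers the relaxation of embeddings used by Goaoc, Paták, Patáková, Tancer and Wagner [GPPTW] to bound Helly numbers. A *homological almost-embedding* of a graph $G$ in a space $S$ is a chain map $\gamma\colon C_*(G)\to C_*(S)$ over $\mathbb Z_2$ that sends each vertex to an odd number of points, and disjoint simplices to chains with disjoint supports.

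**Theorem 1.** *There is an absolute constant $C$ with the following property. Let $S$ be a closed surface of Euler genus $b$. If a simple graph $G$ has an independently even drawing on $S$, or a homological almost-embedding in $S$, then $G$ embeds in a closed surface of Euler genus at most $Cb$, which is orientable if $S$ is. In particular,*
$$g_0(G)\le g(G)\le C\,g_0(G)\qquad\text{and}\qquad \mathrm{eg}_0(G)\le \mathrm{eg}(G)\le C\,\mathrm{eg}_0(G).$$

For drawings, the proof gives slightly more. Call a vertex *even* if every two edges at that vertex cross an even number of times. The embedding can be chosen to keep the cyclic order of the edges, up to reversal, at every even vertex.

The constant that we obtain is computable but enormous, and we do not determine the best one. Some constant factor is unavoidable.

**Example 2.** Fulek and Kynčl [FK1] constructed a graph of genus $5$ and $\mathbb Z_2$-genus at most $4$. The disjoint union of $k$ copies has genus $5k$ and $\mathbb Z_2$-genus at most $4k$. Hence $C\ge 5/4$, and no bound of the form $g_0+o(g_0)$ holds.

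### 1.2 Relation to previous work

Theorem 1 draws on two lines of research.

- **Bounds through excluded minors.** The closest earlier result is that of [FK2]. It uses a theorem of Robertson and Seymour (see [RS]) listing the unavoidable minors of graphs of large genus, and proves that each of these minors has large $\mathbb Z_2$-genus. No explicit function is given there, and we are not aware of a published polynomial bound for general graphs. Linear bounds were known for special families, including those minors [FK2] and complete bipartite graphs [FK3]. Our proof uses no structure theorem for graph minors.

- **Chain maps in place of maps.** The notion that we take from [GPPTW], which builds on Wagner's homological minors [Wag], is that of a homological almost-embedding. There it serves to exclude embeddings. We use it in Section 2.2, where we pull forms back along such chain maps. We do not use the Ramsey-theoretic part of [GPPTW]; random colorings give the uniformity that we need at the cost of a constant factor.

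Describing genus as the rank of a matrix goes back at least to Mohar [Moh]. Rank criteria for independently even drawings and their higher-dimensional analogues appear in [FK3, PT, Sko]. For $k$-complexes in $2k$-manifolds with $k>1$, Avvakumov, Bin and Goaoc [ABG] turn even intersections into homological almost-embeddings. Their argument needs codimension at least two.

Some individual steps adapt known arguments. Lemma 11 extends the rank argument for $K_{3,t}$ in [FK2]. Lemma 13 uses the clustering procedure of Czygrinow, Hańćkowiak and Wawrzyniak [CHW]. Contracting edges and removing loops, as we do in Section 4.2, is a familiar way to prove the weak Hanani–Tutte theorem on surfaces [PSŠ]. For the plane, a version that preserves rotations at even vertices is proved in [FKP].

### 1.3 Further consequences

**Almost-embeddings and homological minors.** Fulek and Kynčl [FK1] asked whether a graph drawn on a surface with no crossings at all between disjoint edges embeds in that surface; see also [PT]. Theorem 1 gives this up to a constant factor in the genus. It does not answer the exact question.

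A graph $H$ is a *homological minor* of $G$ if it has a homological almost-embedding in $G$. Composing this chain map with an embedding of $G$ gives the following.

**Corollary 3.** *If $H$ is a homological minor of $G$, then $g(H)\le C\,g(G)$ and $\mathrm{eg}(H)\le C\,\mathrm{eg}(G)$.*

**Separators.** Bounds that are polynomial in the genus now hold, with the same exponent, for the $\mathbb Z_2$-genus. For instance, an $n$-vertex graph of genus $g$ has a set of $O(\sqrt{(g+1)n})$ vertices whose removal leaves components of size at most $2n/3$ [GHT].

**Corollary 4.** *An $n$-vertex graph of $\mathbb Z_2$-genus $g_0$ has such a separator of size $O(\sqrt{(g_0+1)n})$.*

### 1.4 Proof outline

For an embedded graph, the intersection number of two cycles is a sum of contributions of the vertices. Each contribution is read from the cyclic order of the edges at the vertex. An independently even drawing gives a similar sum, but the contribution of a vertex need not come from any cyclic order. We call such a vertex *wild*. Our task is to remove the wild vertices while multiplying the rank of the intersection form by at most a constant.

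We apply five local reductions that cost nothing. It then suffices to show that a graph to which none applies has $O(b)$ edges, where $b$ is the rank.

A form of low rank pulls back to every minor. This makes all minors sparse, so deleting a small fraction of the vertices, and $O(b)$ more, leaves pieces of bounded size. Only $O(b)$ pieces can contain two cycles that cross there. In every other piece, the number of wild vertices is at most a constant times the size of the boundary. Comparing these estimates bounds the size of the graph.

Section 2 sets up the forms, Section 3 proves the sparsity statements, and Section 4 proves Theorem 1.

### 1.5 Notation

All chains, forms and ranks are over $\mathbb Z_2$. Surfaces are closed and connected, and the Euler genus of $S$ is $\dim H_1(S)$. Graphs are finite, and may have loops and parallel edges unless they are called simple. A *cycle* is a connected $2$-regular subgraph, which we identify with its chain, and $Z(G)$ is the cycle space. For a vertex set $X$, we write $N(X)$ for the set of its neighbors outside $X$.

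Every edge consists of two *darts*, and $D_v$ is the set of darts at $v$. For $x,y\in\mathbb Z_2^{D}$ and $I\subseteq D$, put $x(I)=\sum_{i\in I}x_i$ and $x\cdot y=\sum_i x_iy_i$. We identify a dart with the corresponding unit vector, and set
$$W_v=\{x\in \mathbb Z_2^{D_v}: x(D_v)=0\}.$$
A $1$-chain $z$ defines a vector $z_v\in\mathbb Z_2^{D_v}$, in which each dart receives the coefficient of its edge. Thus $z\in Z(G)$ if and only if $z_v\in W_v$ for all $v$. A form $\Omega$ is *alternating* if $\Omega(z,z)=0$ for all $z$.

## 2 Homological almost-embeddings and crossing systems

This section introduces the objects that replace drawings, and the operations on them that we need.

### 2.1 Crossing systems

**Definition 5.** A *crossing system* $A$ on a graph $G$ assigns to each vertex $v$ a bilinear form $A_v$ on $W_v$ such that
$$A_v(x,y)+A_v(y,x)=x\cdot y. \tag{1}$$
Its *intersection form* on $Z(G)$ is
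$$\Omega_A(z,z')=\sum_v A_v(z_v,z'_v),$$
and its *rank* $\operatorname{rk}A$ is the rank of $\Omega_A$.

The form $\Omega_A$ is symmetric, because every edge has two darts. It vanishes on pairs of vertex-disjoint cycles. Restricting $A$ to a subgraph does not increase the rank.

A vertex $v$ is *tame* if, for some linear order on $D_v$ and some $\tau\in\mathbb Z_2^{D_v}$,
$$A_v(x,y)=\sum_{i<j}x_iy_j+\sum_i\tau_ix_iy_i. \tag{2}$$
Otherwise $v$ is *wild*. Every form of type (2) satisfies (1). A system is tame if all its vertices are. We fix a representation (2) at each tame vertex and record five facts.

- **(T1)** A cyclic shift of the order does not change the form. Indeed, moving the first dart to the end adds $x_1\sum_{j\ne1}y_j+y_1\sum_{i\ne 1}x_i=0$.
- **(T2)** If $I$ is an interval of the order, adding $x(I)y(I)$ preserves tameness. It reverses $I$ and flips $\tau$ on $I$.
- **(T3)** Vertices of degree at most $3$ are tame. Two solutions of (1) differ by a symmetric form, and in these degrees the forms $x_iy_i$ span all symmetric forms on $W_v$.
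- **(T4)** If $A_v$ and $A'_v$ satisfy (1), then $x\mapsto A_v(x,x)+A'_v(x,x)$ is linear. So if $A'_v$ is tame, we can make this function vanish by changing $\tau$. If it already vanishes on the vectors that are zero on a set of darts, we need only change $\tau$ on that set.
- **(T5)** If $i,j$ are cyclically consecutive in (2), then $A_v(i+j,y)$ is a linear combination of $y_i$ and $y_j$. Exchanging $i$ and $j$ in the order adds $y_i+y_j$ to this combination, and does not change $x\mapsto A_v(x,x)$.

The next lemma restates the standard description of embeddings by rotations and twists.

**Lemma 6.**

(a) *If $A$ is tame, then $G$ embeds in a surface of Euler genus $\operatorname{rk}A$, with the cyclic orders given by (2). This surface is orientable if $\Omega_A$ is alternating.*

(b) *A graph embedded in a surface $S$ has a tame system, with the cyclic orders of the embedding, such that $\Omega_A(z,z')$ is the intersection number of $z$ and $z'$ in $S$.*

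*Proof.* Take an oriented disc for each vertex, and draw the darts as radii in counterclockwise order. For each edge with darts $i,j$, attach a band that respects the orientations exactly when $\tau_i\ne\tau_j$. This gives a surface with boundary that deformation retracts onto $G$.

Now draw a second copy of $G$. In each disc, put its vertex in the sector before the first radius. Lead its dart $j$ counterclockwise across the radii $i<j$, and also across radius $j$ if $\tau_j=1$. By the choice of bands, these darts can be joined along the bands without further crossings with the first copy. The crossings between the two copies are counted by (2). So $\Omega_A$ is the intersection form of the surface.

For (a), cap the boundary circles with discs and take the connected sum of the components. The cycles of $G$ span the first homology of the resulting closed surface, whose intersection form is nondegenerate. Its Euler genus is therefore $\operatorname{rk}A$. A closed surface is orientable exactly when its intersection form is alternating.

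For (b), apply the same computation to a regular neighborhood of the graph in $S$, choosing $\tau$ to match its bands. ∎

### 2.2 Pulling back along chain maps

A *local form* on $G$ is a bilinear form $B$ on $C_1(G)$ such that $B(e,f)=0$ for disjoint edges $e,f$, and
$$B(x,y)+B(y,x)=\partial x\cdot\partial y. \tag{3}$$

**Lemma 7.**

(a) *The intersection form of a crossing system extends to a local form.*

(b) *On a simple graph, the restriction of a local form to the cycle space is the intersection form of a crossing system.*

*Proof.* (a) Write $A_v$ as a form of type (2) plus a symmetric form. Extend the first summand to $\mathbb Z_2^{D_v}$ by the same formula, and extend the second symmetrically. At tame vertices we just use (2). The extension $\tilde A_v$ satisfies
$$\tilde A_v(x,y)+\tilde A_v(y,x)=x\cdot y+x(D_v)y(D_v). \tag{4}$$
Hence $B(x,y)=\sum_v\tilde A_v(x_v,y_v)$ is a local form.

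(b) Define a matrix at each vertex $v$. For darts of distinct edges $e,f$ at $v$, use the entry $B(e,f)$. On the diagonal, put $B(e,e)$ at one dart of $e$ and $0$ at the other. By (3), opposite off-diagonal entries sum to $1$, which gives (1). Distinct edges share at most one vertex, so these matrices add up to $B$. ∎

The odd cardinalities in the definition of a homological almost-embedding are exactly what is needed to preserve (3).

**Lemma 8.** *Let $T$ be a graph with a crossing system $A$, and let $B$ be a local form extending $\Omega_A$. Let $G$ be simple, and let $\gamma\colon C_*(G)\to C_*(T)$ be a simplicial chain map such that*

(i) *the vertices of $G$ are sent to pairwise disjoint sets of odd size, and*

(ii) *$B(\gamma e,\gamma f)=0$ for all disjoint edges $e,f$ of $G$.*

*Then $(z,z')\mapsto\Omega_A(\gamma z,\gamma z')$ is the intersection form of a crossing system on $G$. In particular, every simple minor of $T$ has a crossing system of rank at most $\operatorname{rk}A$.*

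*Proof.* By (i), the map $\gamma$ preserves the dot product of $0$-chains. Therefore
$$B(\gamma x,\gamma y)+B(\gamma y,\gamma x)=\gamma\partial x\cdot\gamma\partial y=\partial x\cdot\partial y.$$
Together with (ii), this shows that $B(\gamma\,\cdot,\gamma\,\cdot)$ is a local form, and Lemma 7(b) applies.

For a minor, send each vertex to a vertex of its branch set, and each edge to a path in the union of the two branch sets concerned. Disjoint edges have disjoint images, so (ii) holds. ∎

**Proposition 9.** *Under either hypothesis of Theorem 1, the graph $G$ has a crossing system of rank at most $b$, whose intersection form is alternating if $S$ is orientable. In the case of a drawing, every even vertex is tame, with the cyclic order of the drawing.*

*Proof.* We find a graph $T$ embedded in $S$ and a chain map $\gamma$, and apply Lemma 8 to the system given by Lemma 6(b). The resulting form is a pullback of the intersection form of $S$, which gives the first assertion.

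Given a drawing in general position, obtain $T$ by turning the crossings into vertices. Let $\gamma$ send each edge to the sum of its segments. Each crossing of distinct edges $e,f$ contributes $1$ to $B(\gamma e,\gamma f)$, because their darts alternate there. This proves (ii). If $e,f$ meet at an even vertex $v$, the contributions of their crossings cancel. So the matrix at $v$ built in Lemma 7(b) has the off-diagonal entries prescribed by the order at $v$.

Given a homological almost-embedding, let $\delta>0$ be less than the distance between the supports of the images of any two disjoint simplices. Let $T$ be the $1$-skeleton of a triangulation of $S$ with mesh less than $\delta/10$. Move each point that occurs in the chain map to a vertex of a triangle containing it. Replace each singular edge by an edge path, with the corresponding endpoints, inside the triangles that it meets. The result is a simplicial chain map. Parities and disjointness of supports are preserved, so (i) and (ii) hold. ∎

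### 2.3 Contraction, splitting and truncation

We use three operations that preserve the rank.

**Contraction.** Let $uv$ be an edge with $u\neq v$, and contract it to a vertex $w$. Every $x\in W_w$ extends uniquely over the contracted edge to vectors $x_u\in W_u$ and $x_v\in W_v$. Put
$$A_w(x,y)=A_u(x_u,y_u)+A_v(x_v,y_v).$$
This satisfies (1), and the intersection form is unchanged.

If $u$ and $v$ are tame, then so is $w$. By (T1) we may put the contracted dart last at $u$ and first at $v$. Let $I$ and $I'$ be the ordered sets of remaining darts. Then $A_w$ differs from the form (2) for the concatenation of $I$ and $I'$ by a multiple of $x(I)y(I)$, and (T2) applies.

**Splitting.** A *split* at $v$ is a partition $D_v=P\sqcup Q$ with $|P|,|Q|\ge2$ such that $A_v(x,y)=0$ whenever $x,y\in W_v$ are supported on $P$ and $Q$, respectively. By (1) we then also have $A_v(y,x)=0$.

A vertex with a split is the contraction of two adjacent vertices of degrees $|P|+1$ and $|Q|+1$. To see this, choose $p\in P$ and $q\in Q$, and put $h=p+q$. Each $x\in W_v$ is uniquely $x'+x''+x(P)h$, where $x',x''\in W_v$ are supported on $P$ and $Q$. Set $x^1=x'+x(P)h$ and $x^2=x''+x(P)h$. Expanding gives
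$$A_v(x,y)=A_v(x^1,y^1)+A_v(x^2,y^2)+A_v(h,h)\,x(P)y(P).$$
So we use the restrictions of $A_v$ to $P\cup\{q\}$ and to $Q\cup\{p\}$, with the two added darts forming the new edge. The last term is absorbed as a diagonal term at one dart of that edge.

**Truncation.** Let $u$ be tame, with darts $1<\dots<d$ and $d\ge3$. Replace $u$ by a cycle $r_1\dots r_d$, called a *ring*, in which $r_i$ carries dart $i$. For vectors $x,y$ at $r_i$, let $a_{i-1}$ be the coefficient of $x$ on the edge $r_{i-1}r_i$, where $r_0=r_d$. Put
$$A_{r_i}(x,y)=a_{i-1}y_i+\tau_ix_iy_i.$$
This satisfies (1). For an element of the cycle space, $a_{i-1}=a_0+x_1+\dots+x_{i-1}$. Since $\sum_i y_i=0$, the forms along the ring add up to (2). Thus the new intersection form is the pullback of the old one under the surjection that collapses the ring.

## 3 Sparsity from low rank

Throughout this section, $G$ is a simple graph with a crossing system of rank $b$, whose intersection form is $\Omega$.

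### 3.1 Crossing pairs and tripods

Disjoint pairs of crossing cycles contribute independently to the rank. The next lemma lets different pairs share a bounded number of vertices.

**Lemma 10.** *Let $U_1,\dots,U_p$ be disjoint vertex sets. For each $i$, let $C_i,C'_i$ be cycles with $\Omega(C_i,C'_i)=1$ whose common vertices all lie in $U_i$. Suppose that $C_i\cup C'_i$ has at most $q$ vertices outside $U_i$, and that none of them lies in any $U_j$. Then $p\le 2^qb$.*

*Proof.* Color the vertices outside $\bigcup_j U_j$ red or blue at random. Call $i$ good if the colored vertices of $C_i$ are red and those of $C'_i$ are blue. Some coloring has at least $2^{-q}p$ good indices. For distinct good $i,j$, the cycles $C_i$ and $C'_j$ are disjoint. So the matrix $\Omega(C_i,C'_j)$ over the good indices is the identity. ∎

**Lemma 11.** *Let $F$ be a vertex set. Let $X_1,\dots,X_p$ be disjoint connected vertex sets outside $F$, each with at least three neighbors in $F$. Then $p\le 9(|F|+b)$.*

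*Proof.* By Lemma 8 we may pass to a minor in which each $X_i$ is a single vertex with exactly three neighbors, all in $F$. Color $F$ at random with colors $1,2,3$. For some coloring, $m\ge 2p/9$ of the vertices $X_i$ see all three colors. Keep only these.

Let $L\subseteq\mathbb Z_2^m$ consist of the vectors $x$ such that, for each $w\in F$, the coordinates $x_i$ with $X_i$ adjacent to $w$ sum to zero. It has codimension at most $|F|$. For $x\in L$ and $c\in\{2,3\}$, let $z^c(x)$ give coefficient $x_i$ to the two edges from $X_i$ to the colors $1$ and $c$. This chain lies in the cycle space.

Consider the form $\beta(x,y)=\Omega(z^2(x),z^3(y))$ on $L$. The vertices of colors $2$ and $3$ contribute nothing, and each $X_i$ contributes a multiple of $x_iy_i$. Applying (1) at the vertices of color $1$ gives
$$\beta(x,y)+\beta(y,x)=x\cdot y.$$
The left side has rank at most $2b$. The right side has rank at least $m-2|F|$ on $L$. Hence $m\le2(|F|+b)$. ∎

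### 3.2 The number of edges

We only need a crude bound.

**Lemma 12.** *We have $|E(G)|\le1000\,(|V(G)|+b)$.*

*Proof.* We begin with a statement about matrices. Let $M$ be a $d\times d$ matrix with $M_{ij}+M_{ji}=1$ for $i\ne j$. Color its indices red or blue independently and uniformly. Let $\rho$ be the rank of the submatrix with red rows and blue columns. We claim that
$$\mathbb E\rho\ge (d-100)/200. \tag{5}$$
We may assume that $d\ge 100$.

If $\rho=s$, there are a red $s$-set $I$ and a blue $s$-set $I'$ with $M[I,I']$ invertible. The matrix
$$M'=M+M[\cdot,I']\,M[I,I']^{-1}M[I,\cdot]$$
then vanishes at every position $(i,j)$ with $i$ red and $j$ blue.

Fix $I$ and $I'$, and hence $M'$. Suppose that $M'$ vanishes at all off-diagonal positions of $X\times X$. Then $(M+M^{\mathsf T})[X,X]$ has rank at most $2s$. This matrix has zeros on the diagonal and ones elsewhere, so $|X|\le2s+1$. It follows that a maximal family of disjoint pairs $(i,j)$ with $i\ne j$ and $M'_{ij}\ne0$ has at least $(d-2s-1)/2$ members. Each such pair avoids the pattern (red, blue) independently with probability $3/4$.

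The entropy bound gives $\sum_{s\le d/100}\binom ds\le 2^{0.081d}$. A union bound over $I$ and $I'$ now yields
$$\Pr[\rho\le d/100]\le 2^{0.162d}\,(3/4)^{(0.98d-1)/2}<1/2,$$
which proves (5).

Put $n=|V(G)|$, and pass to a bipartite subgraph, with classes $L$ and $R$, that contains at least half of the edges. Color $R$ at random and give each edge the color of its end in $R$. By (4), we can apply (5) to the matrix of $\tilde A_v$ for each $v\in L$. So for some coloring, the pairing $\sum_{v\in L}\tilde A_v$ between red chains and blue chains has rank at least $|E(G)|/400-n/2$.

On each side, the cycle space has codimension at most $n$. On these two cycle spaces the pairing equals $\Omega$, since no vertex of $R$ meets both colors. Thus $b\ge |E(G)|/400-5n/2$. ∎

### 3.3 Cutting into small pieces

**Lemma 13.** *For every $\varepsilon>0$ there is a constant $K=K(\varepsilon)$ such that the following holds. If $G$ has $n$ vertices, there is a vertex set $F$ with $|F|\le\varepsilon n+Kb$ such that every component of $G-F$ has at most $K$ vertices, all of degree at most $K$ in $G$.*

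*Proof.* If $b\ge n$, take $F=V(G)$. Otherwise $G$ has at most $2000n$ edges. Put into $F$ all vertices of degree greater than $\Delta=8000/\varepsilon$. There are at most $\varepsilon n/2$ of them.

We partition the other vertices into connected clusters, starting with singletons. After step $i$, let $K_i$ be our bound on the size of a cluster, and let $w_i$ be the number of edges between different clusters. So $K_0=1$ and $w_0\le2000n$.

The simple adjacency graph of the clusters is a minor of $G$. By Lemmas 8 and 12, each of its subgraphs with more than $b$ vertices has a vertex of degree less than $4000$. Remove such clusters one at a time until at most $b$ remain. The remaining clusters are joined to each other by at most $b\Delta K_i$ edges.

When a cluster is removed, link it to the neighboring cluster, if any is still present, with which it shares the most edges. These links form a forest that accounts for at least $(w_i-b\Delta K_i)/4000$ edges. A forest is the union of two star forests. Take the one that accounts for more edges, and merge each of its stars into one cluster. We obtain
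$$K_{i+1}=K_i+\Delta K_i^2,\qquad w_{i+1}\le\Bigl(1-\frac1{8000}\Bigr)w_i+b\Delta K_i .$$
After a number $s$ of steps that depends only on $\varepsilon$, we have $w_s\le\varepsilon n/2+s\Delta K_sb$. Add to $F$ one end of each edge that joins different clusters. ∎

## 4 Reduced systems and genus

Our main technical statement is the following.

**Proposition 14.** *There is an absolute constant $C\geq 1$ such that, for every crossing system $A$ on a graph $G$, there is a tame system $A'$ on $G$ with these properties:*

(P1) *$\operatorname{rk}A'\le C\operatorname{rk}A$;*

(P2) *$A'_v=A_v$ at every vertex that is tame for $A$;*

(P3) *if $\Omega_A$ is alternating, then $A'_v(x,x)=A_v(x,x)$ for all $v$ and all $x\in W_v$.*

*Proof of Theorem 1.* Take the system $A$ from Proposition 9 and the system $A'$ from Proposition 14. If $S$ is orientable, then $\Omega_A$ is alternating, and so is $\Omega_{A'}$ by (P3). Lemma 6(a) and (P1) give the required embedding. By (P2), we can use the original cyclic orders at the even vertices of a drawing. ∎

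We prove Proposition 14 by induction. The starting point is the class of *reduced* systems, which are those satisfying the following conditions.

- **(R1)** No wild vertex has a split.
- **(R2)** No two distinct tame vertices are adjacent.
- **(R3)** There are no loops, and every degree is at least $3$.
- **(R4)** No two wild vertices are joined by parallel edges. At each tame vertex, cyclically consecutive darts lead to different vertices.

Section 4.1 shows that reduced systems are small. Section 4.2 treats the systems that violate one of the conditions.

### 4.1 Initialization (reduced systems)

**Lemma 15.** *There is an absolute constant $C\ge1$ such that every reduced system $(G,A)$ satisfies $|E(G)|\le C\operatorname{rk}A$.*

Let $b=\operatorname{rk}A$, and obtain $G^+$ by truncating all tame vertices of $G$. Its intersection form $\Omega$ has rank $b$. By (R1)–(R4), the graph $G^+$ is simple and has minimum degree at least $3$. Its vertices are of two kinds:

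- wild vertices, which have degree at least $4$ and no split;
- ring vertices, each of which has exactly one wild neighbor.

Consecutive vertices of a ring have different wild neighbors.

A *zigzag* is a sequence of four consecutive ring vertices $r_1,r_2,r_3,r_4$ whose wild neighbors are $v,w,v,w$. It gives two cycles $vr_1r_2r_3$ and $wr_2r_3r_4$, which share only $r_2$ and $r_3$. After the ring is collapsed, they meet at a single tame vertex, where their darts alternate. So $\Omega$ takes the value $1$ on this pair.

For a connected vertex set $U$ of $G^+$, let $J_U$ be the graph on $U\cup N(U)$ formed by the edges with an end in $U$. Call $U$ *crossed* if $J_U$ contains two cycles on which $\Omega$ is $1$ and whose common vertices all lie in $U$. Any $U$ that contains a zigzag is crossed.

In the next three claims, $U$ is connected and not crossed.

**Claim 1.** *Let $v\in U$ be wild. Let $H\subseteq J_U$ contain all edges at $v$, and suppose that $H-v$ is connected. Then $H-v-w$ has at least three components for some vertex $w$.*

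*Proof.* Call the neighbors of $v$ *terminals*; there are at least four. A *terminal path* is a path of $H-v$ that joins two distinct terminals.

We first show that no two terminal paths are disjoint. If two were, we could grow them into a partition of $V(H-v)$ into two connected sets. This partitions $D_v$ into sets $P,Q$ of size at least $2$. For distinct $i,i'\in P$ and distinct $j,j'\in Q$, there are cycles through $i,i'$ and through $j,j'$ that meet only at $v$. As $U$ is not crossed, $A_v(i+i',j+j')=0$. So $(P,Q)$ is a split, a contradiction.

Take a spanning tree of $H-v$. Its terminal paths intersect pairwise, so by the Helly property of subtrees they have a common vertex $w$. The tree paths from $w$ to the terminals, which we call *legs*, are then disjoint apart from $w$.

Suppose that two terminals lie in one component of $H-v-w$. Choose a shortest path of $H-v-w$ between two different legs. It meets no other leg, and it extends along these two legs to a terminal path avoiding $w$. Two further legs form a terminal path disjoint from it, a contradiction. Hence the terminals other than $w$ lie in distinct components. ∎

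**Claim 2.** *Every nonempty $X\subseteq U$ has $|N(X)|\ge3$.*

*Proof.* Let $X$ be an inclusion-minimal counterexample. Then $X$ is connected. Since $G^+$ is simple with minimum degree at least $3$, we have $|X|\ge2$.

Suppose that $X$ has no wild vertex, so that it lies in one ring. A proper arc with at least two vertices has two wild neighbors and a neighbor on the ring. So $X$ is the whole ring. Its wild neighbors then alternate between two vertices, and $X$ contains a zigzag. This is impossible, so $X$ contains a wild vertex $v$.

Next we show that $J_X$ has no cut vertex. Deleting a vertex of $N(X)$ leaves it connected, because $X$ is connected. Suppose that $J_X-c$ is disconnected for some $c\in X$. If a component $Y$ contains at most one vertex of $N(X)$, then $Y\cap X$ has at most two neighbors. By minimality, $Y\cap X$ is empty, so $Y$ is a single vertex of $N(X)$. Since $|N(X)|\le2$, some component is of this kind, and then all the others are too. This gives $X=\{c\}$, a contradiction.

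Claim 1 now gives a vertex $w$ such that $J_X-v-w$ has at least three components. One of them avoids $N(X)$. It is a proper subset of $X$ whose neighbors lie in $\{v,w\}$, contrary to minimality. ∎

**Claim 3.** *The set $U$ contains at most $9|N(U)|$ wild vertices.*

*Proof.* Mark the vertices of $N(U)$ and the cut vertices of $J_U$. Let $\mathcal T$ be the incidence tree between the marked vertices and the blocks of $J_U$. Call a block *large* if it has at least three vertices.

A large block has at least three marked vertices. Indeed, either all its vertices are marked, or Claim 2 applies to the set of its unmarked vertices. Every other block is a bridge, and both its ends are marked. So all leaves of $\mathcal T$ belong to $N(U)$, and
$$\sum_{x:\ \deg_{\mathcal T}x\ge3}\deg_{\mathcal T}x\le3|N(U)|. \tag{6}$$

A wild cut vertex either lies in a large block or has degree at least $4$ in $\mathcal T$. By (6), there are at most $3|N(U)|$ wild cut vertices in $U$.

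Now let $H$ be a large block with $s$ marked vertices. Start with a cycle of $H$, and add an ear through each marked vertex not yet covered. This gives a $2$-connected subgraph $H_0$ that contains all marked vertices of $H$ and has at most $2s$ vertices of degree at least $3$.

Let $v$ be an unmarked wild vertex of $H$. By Claim 1, some $H-v-w$ has at least three components. By Claim 2, each contains a marked vertex. So $H_0-v-w$ also has at least three components. As $H_0$ is $2$-connected, it contains $v$, and $v$ has a neighbor in each of these components. Thus $v$ has degree at least $3$ in $H_0$.

Hence $H$ has at most $2s$ unmarked wild vertices. By (6), summing over the large blocks gives at most $6|N(U)|$. ∎

*Proof of Lemma 15.* Let $G^+$ have $n$ vertices, of which $t$ are wild.

**Step 1: bounding $n$ in terms of $t$.** In every ring of length $d\ge4$, choose $\lfloor d/4\rfloor$ disjoint arcs of four vertices. Regard a ring of length $3$ as one arc. This gives at least $(n-t)/7$ arcs. Each has at least three distinct wild neighbors or is a zigzag. Lemma 11 bounds the number of arcs of the first kind by $9(t+b)$. Lemma 10, with $q=2$, bounds the number of the second kind by $4b$. Therefore
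$$n\le 64t+91b. \tag{7}$$

**Step 2: the crossed pieces.** Apply Lemma 13 to $G^+$ with $\varepsilon=10^{-7}$, obtaining $F$ and an absolute constant $K$. Each component $U$ of $G^+-F$ has $N(U)\subseteq F$ and $|N(U)|\le K^2$. By Lemma 10, at most $2^{K^2}b$ components are crossed. Together they have at most $K2^{K^2}b$ vertices.

**Step 3: the other pieces.** Let $U_1,\dots,U_p$ be the components that are not crossed. By Claim 2 and Lemma 11, we have $p\le9(|F|+b)$. Contract each $U_i$ to a vertex, and apply Lemmas 8 and 12 to the simple bipartite graph between these vertices and $F$. This gives
$$\sum_i|N(U_i)|\le1000\,(p+|F|+b)\le10^4(|F|+b).$$
By Claim 3, these components contain at most $9\cdot10^4(|F|+b)$ wild vertices.

**Step 4: conclusion.** Adding the vertices of $F$, and using $|F|\le10^{-7}n+Kb$, we obtain
$$t\le10^5(|F|+b)+K2^{K^2}b\le n/100+K'b$$
for an absolute constant $K'$. With (7), this gives $0.36\,n\le(64K'+91)b$. Finally, $|E(G)|\le|E(G^+)|\le1000(n+b)$ by Lemma 12. ∎

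Proposition 14 follows for reduced systems. At each wild vertex, choose any order and choose $\tau$ as in (T4). Properties (P2) and (P3) hold, and $\operatorname{rk}A'\le|E(G)|\le C\operatorname{rk}A$.

### 4.2 The induction

We keep the constant $C$ of Lemma 15 and use lexicographic induction on the pair
$$\Bigl(\ \sum_{v\text{ wild}}(\deg v-3),\quad |V(G)|+2|E(G)|\ \Bigr).$$
By (T3), every term of the sum is positive. A system that is not reduced falls under one of the five cases below, and we use the first that applies.

**Case 1: a wild vertex has a split.** Split it as in Section 2.3. If its degree is $d$, the two new degrees are at least $3$ and sum to $d+2$, so the first parameter decreases. Apply the induction hypothesis, then contract the new edge. Contraction preserves tameness and the intersection form, and (P1)–(P3) carry over.

**Case 2: two distinct tame vertices are adjacent.** Contract an edge between them. The new vertex is tame, so the induction hypothesis leaves its form unchanged. Undo the contraction using the original two forms.

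**Case 3: a tame vertex $u$ has a loop $a$.** By (T1), write the order at $u$ as $p<I<q<O$, where $p,q$ are the darts of $a$. Let $z_a$ be the coefficient of $a$ in $z\in Z(G)$. Formula (2) gives
$$\Omega_A(a,z)=z_u(I)+\eta\,z_a,\qquad \eta=1+\tau_p+\tau_q .$$
We define a smaller system $(G_1,A_1)$ from the orthogonal complement $a^\perp$ in $Z(G)$.

Suppose that $\eta=0$. Delete $a$, and replace $u$ by two tame vertices carrying $I$ and $O$, with the inherited orders and coefficients $\tau$. Then $a^\perp=Z(G_1)\oplus\langle a\rangle$. The term $x(I)y(O)$ of (2) vanishes on $Z(G_1)$, so $\Omega_A$ restricts to $\Omega_{A_1}$ there. Put $\kappa=0$ if $z_u(I)$ vanishes on all of $Z(G)$, and $\kappa=2$ otherwise.

Suppose that $\eta=1$; then $\Omega_A$ is not alternating. We have $Z(G)=\langle a\rangle\oplus a^\perp$, and the equation $z_a=z_u(I)$ identifies $a^\perp$ with the cycle space of $G_1=G-a$. Substitute $x_p=x_q=x(I)=x(O)$ in (2), and likewise for $y$. The result is the form (2) on $I\cup O$, plus $x(I)y(I)$. Use this form at $u$; it is tame by (T2). Put $\kappa=1$.

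In both situations,
$$\operatorname{rk}A=\operatorname{rk}A_1+\kappa.$$
The construction and the number $\kappa$ do not depend on the forms at the vertices other than $u$. Apply the induction hypothesis to get $A'_1$. By (P2), it keeps the forms at the vertices that replace $u$. Restoring $u$ with its original form therefore gives a tame system $A'$ with
$$\operatorname{rk}A'=\operatorname{rk}A'_1+\kappa\le C\operatorname{rk}A_1+\kappa\le C\operatorname{rk}A .$$
Properties (P2) and (P3) are inherited.

**Case 4: a vertex $u$ has degree at most $2$.** This vertex is tame. By Cases 2 and 3, it has no loop and its neighbors are wild.

If $\deg u\le1$, delete $u$ and apply the induction hypothesis. Reinsert the missing dart, if there is one, anywhere in the order at the neighbor, and choose its coefficient $\tau$ by (T4). The cycle space is unaffected.

If $\deg u=2$, contract an edge $uv$. Under the natural identification of darts, this changes $A_v$ by a multiple of one diagonal term $x_iy_i$. Apply the induction hypothesis and subtract that term again. By (T2), the result is tame.

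**Case 5: there is a loop at a wild vertex, or (R4) fails.** We treat the failure of (R4) first. There are then parallel edges $e,f$ whose darts are cyclically consecutive at each tame end. At least one end is wild. Let $a=e+f$, so that
$$Z(G)=Z(G-f)\oplus\langle a\rangle .$$
Apply the induction hypothesis to the restriction of $A$ to $G-f$, whose rank is at most $\operatorname{rk}A$.

Now reinsert $f$. At an end that was tame for $A$, restore the original form, which is consistent by (P2). At an end that was wild, put the dart of $f$ next to that of $e$. If $\Omega_A$ is alternating, choose the new coefficients $\tau$ by (T4), so that (P3) holds. By (T5), the resulting tame system satisfies
$$\Omega_{A'}(a,z)=\lambda z_e+\mu z_f$$
for some $\lambda,\mu\in\mathbb Z_2$, where $z_e,z_f$ are the coefficients of $e,f$ in $z$.

Exchanging the two darts at a formerly wild end flips both $\lambda$ and $\mu$, so we may assume that $\lambda=0$. Then $\mu=\Omega_{A'}(a,a)$. If $\Omega_A$ is alternating, this is zero by (P3). Otherwise we make it zero by changing $\tau$, if necessary, at the dart of $f$ at that end. Now $a$ lies in the radical of $\Omega_{A'}$, so reinserting $f$ has not changed the rank.

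A loop $f$ at a wild vertex is handled in the same way. Delete it, apply the induction hypothesis, and reinsert its two darts consecutively, using (T4) in the alternating case. Then $\Omega_{A'}(f,z)=\mu z_f$, and $\mu$ is zero or can be made zero as above.

This completes the induction, and with it the proofs of Proposition 14 and Theorem 1. ∎
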